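\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathfrak H}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nn}{\mathfrak n}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Br}{Br}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{The inverse Galois problem for $\SL_2(\FF_p)$ in positive characteristic}
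\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field of positive characteristic. We prove that, for every prime $p\geq 5$, both $\PSL_2(\FF_p)$ and $\SL_2(\FF_p)$ are Galois groups of regular extensions of $k(t)$. The same holds for $\SL_2(\ZZ/N\ZZ)$ with $N$ odd. In particular, these groups are Galois groups over every global function field. The extensions come from reductions of nine modular and Shimura curves of genus $0$. A parity argument in real quadratic fields shows that one of the nine always has the required field of constants.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement}
A finite group $G$ is \defi{regular} over a field $k$ if there is a Galois extension $L/k(t)$ with group $G$ such that $k$ is algebraically closed in $L$. This property passes to quotients of $G$ and to extensions of $k$. The \defi{Regular Inverse Galois Problem} asks if every finite group is regular over every field. It is therefore a question about $\QQ$ and the fields $\FF_\ell$. Fried and V\"olklein \cite{FV} showed that $G$ is regular over $\FF_\ell$ when $\ell$ is large in terms of $G$. For a fixed $\ell$, their theorem does not cover any infinite family of groups.

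Consider the simple groups $\PSL_2(\FF_p)$ with $p\geq 5$. Shih \cite{Shih} showed that $\PSL_2(\FF_p)$ is regular over $\QQ$ when one of $2,3,7$ is a non-square modulo $p$, and Malle \cite{Malle} added $5$ to this list. Zywina \cite{Zyw} realized $\PSL_2(\FF_p)$ over $\QQ$ for every $p$. His construction gives one number field for each $p$ rather than a cover of the line, so it cannot be reduced modulo $\ell$. Much less is known for $\SL_2(\FF_p)$. According to \cite{Kar}, the recorded realizations over $\QQ$ are those with $p\in\{5,7,11,13,19\}$.

In characteristic $\ell\neq p$, Igusa's work on modular curves \cite{Igusa} shows that both groups are regular over $\FF_q$ when $q$ is a square modulo $p$. The difficulty thus lies with finite fields of odd degree, and above all with $\FF_\ell$. For each fixed $\ell$, Igusa's covers and the good reductions of Shih's covers miss a set of primes $p$ of positive density. We remove all conditions on $p$ and $\ell$.

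\begin{theorem}\label{T:main}
Let $k$ be a field of positive characteristic. For every odd integer $N\geq 1$, the group $\SL_2(\ZZ/N\ZZ)$ is regular over $k$. In particular, $\SL_2(\FF_p)$ and $\PSL_2(\FF_p)$ are regular over $k$ for every prime $p\geq 5$.
\end{theorem}

\begin{corollary}\label{C:global}
\hfill
\begin{enumerate}[\upshape(i)]
\item For every $N\geq 1$, the group $\SL_2(\ZZ/N\ZZ)$ is a Galois group over every global function field.
\item If $K$ is any global field, then $\PSL_2(\FF_p)$ is a Galois group over $K$ for all but finitely many $p$. There are no exceptions if $K$ is $\QQ$ or a function field.
\end{enumerate}
\end{corollary}

The number field case of (ii) comes directly from Zywina's theorem.

\begin{remark}
Theorem~\ref{T:main} settles the regular problem for these groups over every prime field other than $\QQ$. We do not answer the questions over $\QQ$ left open by \cite{Zyw}, namely the regularity of $\PSL_2(\FF_p)$ and the realization of $\SL_2(\FF_p)$ for all $p$. Nor do we treat $\PSL_2(\FF_{p^d})$ with $d>1$.
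\end{remark}

\subsection{The curves}\label{SS:curves}
Each row of Table~\ref{table} gives a totally real field $F$ and an ideal $\dd$ of its ring of integers $\ZZ_F$. We attach to the row a quaternion algebra $B$ over $F$ and an order $\OO\subseteq B$ as follows.
\begin{itemize}
\item If $F=\QQ$, then $B=M_2(\QQ)$, and $\OO$ consists of the integral matrices that are upper triangular modulo $\dd$.
\item If $F$ is quadratic, then $B$ is ramified exactly at $\dd$ and one real place, and $\OO$ is a maximal order.
\end{itemize}
Embed $F$ in $\mathbb R$ by the place where $B$ is split. Let $\OO^1$ be the group of elements of $\OO$ of reduced norm $1$. Then $\Gamma^1:=\OO^1/\{\pm1\}$ is a Fuchsian group acting on the upper half-plane $\HH$. We write $\HH^*$ for the union of $\HH$ and the cusps, which exist only when $F=\QQ$.

\begin{table}[ht]
\[
\begin{array}{c|l|l|l}
\text{row} & F & \dd & \text{signature of }\Gamma^1\\ \hline
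1 & \QQ & (1) & (2,3,\infty)\\
2 & \QQ & (2) & (2,\infty,\infty)\\
3 & \QQ & (3) & (3,\infty,\infty)\\
4 & \QQ & (5) & (2,2,\infty,\infty)\\
5 & \QQ(\sqrt2) & (\sqrt2) & (3,3,4)\\
6 & \QQ(\sqrt3) & (1+\sqrt3) & (3,3,6)\\
7 & \QQ(\sqrt6) & (2+\sqrt6) & (2,3,3,3)\\
8 & \QQ(\sqrt{10}) & (2,\sqrt{10}) & (2,3,3,3,3)\\
9 & \QQ(\sqrt3) & (\sqrt3) & (2,2,2,6)
\end{array}
\]
\caption{Nine curves of genus $0$.}\label{table}
\end{table}

In every row, the curve $\Gamma^1\backslash\HH^*$ has genus $0$. The last column lists the orders of its elliptic points, with one symbol $\infty$ for each cusp. These data are taken from \cite[Tables 4.1 and 4.2]{Voight}.

\subsection{The covers}
Let $\ell$ and $p$ be distinct primes with $p$ odd. For a given row, let $R$ be the ring of elements of $F$ that are integral away from $\dd$. We say that the row is \defi{adapted} to $(\ell,p)$ if there are primes $\lambda$ and $\p$ of $F$, not dividing $\dd$, and a totally positive element $\pi\in R$ such that
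\begin{equation}\label{E:adapted}
\ZZ_F/\lambda=\FF_\ell,\qquad F_\p=\QQ_p,\qquad \pi R=\lambda R,\qquad \pi \text{ is a square modulo }\p.
\end{equation}
Since $\ell\neq p$, the element $\pi$ is a unit at $\p$. The last condition therefore says that $\pi$ is a square in $F_\p$.

Set $\PSL_2(\ZZ/p^n\ZZ):=\SL_2(\ZZ/p^n\ZZ)/\{\pm I\}$. Given a Galois extension of $\FF_\ell(t)$, we call a point of $\PP^1(\overline{\FF}_\ell)$ \defi{even} if its inertia groups have even order. Theorem~\ref{T:main} will be deduced from the next two results.

\begin{theorem}\label{T:covers}
Suppose that a row of Table~\ref{table} is adapted to $(\ell,p)$. Then for every $n\geq 1$ there is a regular Galois extension of $\FF_\ell(t)$ with group $\PSL_2(\ZZ/p^n\ZZ)$. If the row is one of the first eight, the extension can be chosen to have at most three even points.
\end{theorem}

\begin{theorem}\label{T:adapted}
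For all distinct primes $\ell$ and $p$ with $p$ odd, some row of Table~\ref{table} is adapted to $(\ell,p)$. If $\ell$ is odd, one of the first eight rows is adapted to $(\ell,p)$.
\end{theorem}

The covers in Theorem~\ref{T:covers} are reductions of classical ones. Row 1 gives Igusa's construction, and rows 2--4 give Shih's construction in characteristic $\ell$. The remaining rows rest on Shimura's canonical models \cite{Shimura}. Their reductions were studied by Ihara \cite{Ihara}, who worked over the quadratic extension of the residue field. Over number fields, Clark and Voight \cite{CV} obtained regular realizations from congruence covers of triangle curves. Demeio and Gvirtz-Chen \cite{DG} used the Galois action on the components of Hilbert modular surfaces to realize groups $\PSL_2(\FF_{p^2})$. The new point here is Theorem~\ref{T:adapted}, which shows that finitely many curves suffice for all pairs $(\ell,p)$.

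\section{Basic properties and an overview}

Fix a row of Table~\ref{table}. A hat denotes the finite adelic version of a ring. We write $F_+^\times$ for the group of totally positive elements of $F$, and $B_+^\times$ for the group of elements of $B$ whose reduced norm lies in $F_+^\times$.

\subsection{Units and elliptic points}

\begin{lemma}\label{L:units}
\hfill
\begin{enumerate}[\upshape(i)]
\item Every non-zero ideal of $R$ has a totally positive generator.
\item The elements of $F_+^\times$ having even valuation at every prime $v\nmid\dd$ form at most two classes modulo $(F^\times)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
All the fields in the table have class number $1$ except $\QQ(\sqrt{10})$, whose class group has order $2$ and is generated by $\dd$. So $R$ is a principal ideal domain. In rows 5--9, the ring $R$ has a unit of negative norm, namely
\[
1+\sqrt2,\qquad 1+\sqrt3,\qquad 2+\sqrt6,\qquad 3+\sqrt{10},\qquad \sqrt3,
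\]
respectively. Since also $-1\in R^\times$, the sign map $R^\times\to\{\pm1\}^{[F:\QQ]}$ is surjective in every row. This proves (i).

An element as in (ii) is a square times a totally positive unit of $R$. By the unit theorem, $R^\times/(R^\times)^2$ has order at most $2^{[F:\QQ]+1}$. The kernel of the sign map on this group thus has order at most $2$.
\end{proof}

\begin{lemma}\label{L:elliptic}
Let $\Gamma$ be a Fuchsian group containing $\Gamma^1$ with index at most $2$. Then $\Gamma\backslash\HH^*$ has genus $0$. In rows 1--8, it has at most three elliptic points of even order.
\end{lemma}
\begin{proof}
The curve $\Gamma\backslash\HH^*$ is covered by the genus $0$ curve $\Gamma^1\backslash\HH^*$, which gives the first claim. In rows 1--8, the set $E$ of elliptic points of even order on $\Gamma^1\backslash\HH^*$ has at most two elements. We may thus assume that $\Gamma\neq\Gamma^1$.

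The group $\Gamma/\Gamma^1$ then acts on $\Gamma^1\backslash\HH^*\cong\PP^1(\CC)$ through an involution. This involution has two fixed points and preserves $E$. An elliptic point of even order on the quotient is the image either of a fixed point or of two interchanged points of $E$. There is at most one point of the second kind.
\end{proof}

\subsection{Canonical models}
For a non-zero ideal $\nn$ of $\ZZ_F$, let $U(\nn)$ be the kernel of $\widehat\OO^\times\to(\OO/\nn\OO)^\times$. We shall use the following known results. When $F\neq\QQ$, they are due to Shimura \cite{Shimura} and Morita \cite{Morita}; see Carayol \cite{Carayol} for the adelic formulation and another proof of (iii). When $F=\QQ$, they are the standard properties of the modular curve of full level $\nn$, cf.~\cite{DR}.

\begin{theorem}\label{T:Shimura}
Let $U=U(\nn)$. There is a smooth projective curve $Y$ over $F$, not necessarily geometrically connected, with
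\[
Y(\CC)=B_+^\times\backslash\big(\HH^*\times\widehat B^\times/U\big)
\]
and with the following properties.
\begin{enumerate}[\upshape(i)]
\item If $g\in\widehat B^\times$ normalizes $U$, then $[z,h]\mapsto[z,hg]$ is an automorphism of $Y$ defined over $F$.
\item The map $[z,h]\mapsto\nrd(h)$ identifies the set of geometric components of $Y$ with
\[
\widehat F^\times/F_+^\times\nrd(U).
\]
The group $\Gal(\overline F/F)$ acts on this set by translation through the reciprocity map of class field theory.
\item Fix a prime $\lambda\nmid\dd$. If $\nn$ is sufficiently divisible among the ideals prime to $\lambda$, then $Y$ has a smooth projective model over the ring of integers of $F_\lambda$.
\end{enumerate}
\end{theorem}

The sign convention for the reciprocity map in (ii) will not matter, since we only need to know when a Frobenius element acts trivially.

\subsection{Brief overview}
Level $\p$ structure on a Shimura curve gives a cover with group $\PGL_2(\FF_p)$. Its geometric monodromy group may be only $\PSL_2(\FF_p)$, in which case the cover involves a quadratic extension of constants. After reduction modulo $\lambda$, this extension disappears when a totally positive generator $\pi$ of $\lambda$ is a square modulo $\p$.

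For the $j$-line we have $\pi=\ell$, and we recover Igusa's condition. Now suppose that $\ell$ is \emph{not} a square modulo $p$. Suppose also that $p$ splits in a real quadratic field $F$, and that $\pi\in F$ has norm $\ell$ up to a square modulo $p$. The residues of $\pi$ at the two primes above $p$ then have a non-square product, so exactly one of them is a square. Thus the failure of the modular curve forces one of two covers of a Shimura curve to succeed.

We carry out this argument in \S\ref{S:choice}. The covers are constructed in \S\ref{S:reduction}, and their ramification is studied in \S\ref{S:ramification}. In \S\ref{S:lift} we pass from $\PSL_2$ to $\SL_2$.

\section{Choice of the curve}\label{S:choice}

Fix distinct primes $\ell$ and $p$ with $p$ odd.

\begin{lemma}\label{L:parity}
Let $F$ be a quadratic field in which $p$ splits. Let $\pi\in F$ be a unit at both primes above $p$, and suppose that $N_{F/\QQ}(\pi)$ is a non-square modulo $p$. Then $\pi$ is a square modulo one of these two primes.
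\end{lemma}
\begin{proof}
Both residue fields are $\FF_p$, and the product of the two residues of $\pi$ is the residue of $N_{F/\QQ}(\pi)$. The product of two non-squares in $\FF_p^\times$ is a square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:adapted}]
If $\ell$ is a square modulo $p$, then row 1 is adapted with $\pi=\ell$. Assume from now on that $\ell$ is a non-square modulo $p$.

Suppose that some $D\in\{2,3,5\}-\{\ell\}$ is a non-square modulo $p$; in particular, $D\neq p$. Then the row with $F=\QQ$ and $\dd=(D)$ is adapted with $\pi=D\ell$. This always applies when $p=3$ or $p=5$, since two of the numbers $2,3,5$ are then non-squares.

We may therefore assume that $p\geq7$ and that every element of $\{2,3,5\}-\{\ell\}$ is a square modulo $p$. There are three cases.

\smallskip
\noindent\emph{Case $\ell=2$.} Use row 9, with $\lambda=(1+\sqrt3)$ and $\pi=3+\sqrt3=\sqrt3\,(1+\sqrt3)$. The element $\pi$ is totally positive and generates $\lambda R$. The prime $p$ splits in $\QQ(\sqrt3)$, and $N_{F/\QQ}(\pi)=6$ is a non-square modulo $p$.

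\smallskip
\noindent\emph{Case $\ell=3$.} Use row 8, with the totally positive element $\pi=4+\sqrt{10}$. It has norm $6$, so $\pi\ZZ_F=\dd\lambda$ for a prime $\lambda$ of norm $3$. Since $2$ and $5$ are squares modulo $p$, the prime $p$ splits in $\QQ(\sqrt{10})$ and $6$ is a non-square modulo $p$.

\smallskip
\noindent\emph{Case $\ell\geq5$.} At least one $m\in\{2,3,6\}$ is a square modulo $\ell$. Use the row among 5, 6 and 7 with $F=\QQ(\sqrt m)$. Both $\ell$ and $p$ split in $F$. Let $\lambda$ be a prime above $\ell$. By Lemma~\ref{L:units}(i), the ideal $\lambda R$ has a totally positive generator $\pi$. Since $\dd$ divides $2$, we have $N_{F/\QQ}(\pi)=2^i\ell$ for some $i\in\ZZ$. This is a non-square modulo $p$.

\smallskip
In each case, Lemma~\ref{L:parity} gives a prime $\p$ for which \eqref{E:adapted} holds. Row 9 was used only for $\ell=2$.
\end{proof}

\begin{example}
Take $p=311$ and $\ell=11$. The numbers $2,3,5,7$ are squares modulo $311$ and $11$ is not, so the criteria of Igusa, Shih and Malle all fail. In row 6, the totally positive element $\pi=5+\sqrt3$ has norm $22$. We have $25^2\equiv3\pmod{311}$, and $\pi$ reduces to the square $30$ modulo $\p=(311,\sqrt3-25)$. So row 6 is adapted to $(11,311)$.
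\end{example}

\section{Reduction modulo $\lambda$}\label{S:reduction}

Fix a row adapted to $(\ell,p)$, together with $\lambda$, $\p$ and $\pi$ as in \eqref{E:adapted}. Fix $n\geq1$ and put $G:=\PSL_2(\ZZ/p^n\ZZ)$.

\subsection{The adelic groups}
Let $\Delta$ be the normalizer of $\widehat\OO$ in $\widehat B^\times$. Its component at a prime $v\nmid\dd$ is $F_v^\times\OO_v^\times$. If $\dd$ is prime, its component at $\dd$ is $\OO_\dd^\times w^{\ZZ}$, where $\nrd(w)$ is a uniformizer of $F_\dd$. Here $w$ is an Atkin--Lehner element when $F=\QQ$, and a uniformizer of the division algebra $B_\dd$ otherwise. For every $v$, the reduced norm maps $\OO_v^\times$ onto the unit group of $F_v$.

Identify $\OO_\p$ with $M_2(\ZZ_p)$ and define
\[
\Delta^+:=\{g\in\Delta : \det(g_\p)\in(\QQ_p^\times)^2\}.
\]
The component of $\Delta^+$ at $\p$ is $\QQ_p^\times\SL_2(\ZZ_p)$. Dividing by scalars and reducing modulo $p^n$ gives a surjective homomorphism
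\[
r\colon\Delta^+\to G.
\]
Let $\Delta^0$ be its kernel. It contains the scalars $\QQ_p^\times$ at $\p$ and agrees with $\Delta$ away from $\p$. Therefore,
\begin{equation}\label{E:norms}
\nrd(\Delta^0)=\nrd(\Delta^+)=\big\{x\in\widehat F^\times : v(x)\text{ is even for all }v\nmid\dd,\text{ and }x_\p\in(F_\p^\times)^2\big\}.
\end{equation}

Define $\Gamma:=(B_+^\times\cap\Delta^+)/F^\times$. This group acts faithfully on $\HH$.

\begin{lemma}\label{L:index}
The group $\Gamma$ contains $\Gamma^1$ with index at most $2$.
\end{lemma}
\begin{proof}
We have $\OO^1\subseteq B_+^\times\cap\Delta^+$. The reduced norm induces a homomorphism $\Gamma\to F_+^\times/(F^\times)^2$. Its image has order at most $2$ by \eqref{E:norms} and Lemma~\ref{L:units}(ii). An element of its kernel has a representative $\gamma\in B^\times\cap\Delta$ with $\nrd(\gamma)=1$. The local description of $\Delta$ shows that $\gamma\in\OO_v^\times$ for every $v$. Hence $\gamma\in\OO^1$.
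\end{proof}

Choose an ideal $\nn$ that is divisible by $\p^n$ and prime to $\lambda$. Let $U=U(\nn)$, and let $Y$ be the curve of Theorem~\ref{T:Shimura}. We take $\nn$ divisible enough that Theorem~\ref{T:Shimura}(iii) applies and that every geometric component of $Y$ has genus at least $2$. For $F=\QQ$, the latter holds once the level is at least $7$. For $F\neq\QQ$, it holds once the cocompact groups uniformizing the components are torsion-free.

The group $U$ is normal in $\Delta$. Since $p$ is odd, every element of $1+p^n\ZZ_p$ has a square root in $1+p^n\ZZ_p$, and so $U\subseteq\Delta^0$. We thus have finite groups
\[
A:=\Delta^+/F^\times U\qquad\text{and}\qquad A^0:=\Delta^0/F^\times U,
\]
and $r$ induces an isomorphism $A/A^0\cong G$. By Theorem~\ref{T:Shimura}(i), the group $A$ acts on $Y$ by automorphisms defined over $F$.

Let $Y'$ be the geometric component of $Y$ consisting of the points $[z,1]$, and let $A'$ be its stabilizer in $A$.

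\begin{lemma}\label{L:faithful}
The natural map $\Gamma\to A$ has image $A'$. The group $A'$ acts faithfully on $Y'$, and $Y'(\CC)/A'=\Gamma\backslash\HH^*$.
\end{lemma}
\begin{proof}
An element $g\in\Delta^+$ stabilizes $Y'$ if and only if $g\in B_+^\times U$. For $\gamma\in B_+^\times\cap\Delta^+$, we have $[z,\gamma]=[\gamma^{-1}z,1]$. This proves the first and last assertions.

Suppose that $g$ fixes every point of $Y'$. For each $z\in\HH$, there is then an element $b\in B_+^\times\cap gU$ with $bz=z$. Since $B$ is countable, one such $b$ fixes infinitely many points of $\HH$. This $b$ lies in $F^\times$, and hence $g\in F^\times U$.
\end{proof}

\subsection{The special fiber}\label{SS:special}
Let $\mathcal Y$ be a smooth projective model of $Y$ over the ring of integers of $F_\lambda$. Its special fiber $Y_0$ is a curve over $\FF_\ell$. The scheme $\mathcal Y$ is the minimal regular model of its generic fiber, so the action of $A$ extends to $\mathcal Y$. In particular, $A$ acts on $Y_0$ by automorphisms defined over $\FF_\ell$.

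Fix an embedding $\overline F\hookrightarrow\overline F_\lambda$, where $\overline F$ is the algebraic closure of $F$ in $\CC$. Since $\mathcal Y$ is smooth and proper, its Stein factorization is finite \'etale over the base. Specialization therefore gives a bijection between the geometric components of $Y$ and those of $Y_0$. This bijection respects the actions of $A$ and of $\Gal(\overline F_\lambda/F_\lambda)$.

Over the ring of integers of the maximal unramified extension of $F_\lambda$, the component $Y'$ determines a connected component $\mathcal Y'$ of $\mathcal Y$. Let $Y_0'$ be its special fiber.

\begin{lemma}\label{L:special}
\hfill
\begin{enumerate}[\upshape(i)]
\item The group $A'$ acts faithfully on $Y_0'$.
\item The curve $Y_0'/A'$ has genus $0$.
\item Let $g\in A'-\{1\}$. Every point of $Y_0'$ fixed by $g$ is the specialization of a geometric point of $Y'$ fixed by $g$.
\end{enumerate}
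\end{lemma}
\begin{proof}
The automorphism scheme of a smooth proper relative curve with geometrically connected fibers of genus at least $2$ is finite and unramified over the base \cite[Theorem 1.11]{DM}. An automorphism of $\mathcal Y'$ that is trivial on $Y_0'$ is therefore trivial. Part (i) now follows from Lemma~\ref{L:faithful}.

Since $p\neq\ell$, smooth proper base change gives an $A'$-equivariant isomorphism
\[
H^1_{\text{\'et}}(Y_0',\QQ_p)\cong H^1_{\text{\'et}}(Y',\QQ_p).
\]
Taking invariants, we see that $Y_0'/A'$ and $Y'/A'$ have the same genus. This genus is $0$ by Lemmas~\ref{L:elliptic}, \ref{L:index} and \ref{L:faithful}.

For (iii), note that the fixed scheme of $g$ in $\mathcal Y'$ is the inverse image of the diagonal under $(1,g)\colon\mathcal Y'\to\mathcal Y'\times\mathcal Y'$. The diagonal of a smooth relative curve is a Cartier divisor, so the fixed scheme is locally defined by one equation. By (i), it does not contain $Y_0'$. Krull's principal ideal theorem now shows that each of its closed points lies on a one-dimensional component that meets the generic fiber.
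\end{proof}

Note that Lemma~\ref{L:special} allows $\ell$ to divide the order of $A'$. We shall not need to assume that the reduced cover is tame.

\subsection{The field of constants}\label{SS:constants}

\begin{lemma}\label{L:components}
The map $Y_0/A^0\to Y_0/A$ induces a bijection on geometric components. All geometric components of both curves are defined over $\FF_\ell$.
\end{lemma}
\begin{proof}
By Theorem~\ref{T:Shimura}(ii) and \S\ref{SS:special}, the two sets of geometric components are
\[
\widehat F^\times/F_+^\times\nrd(\Delta^0)\qquad\text{and}\qquad\widehat F^\times/F_+^\times\nrd(\Delta^+).
\]
They coincide by \eqref{E:norms}.

Let $\varpi$ be an id\`ele whose component at $\lambda$ is a uniformizer and whose other components are $1$. The Frobenius of $\FF_\ell$ acts on these sets as multiplication by $\varpi^{\pm1}$. By \eqref{E:adapted}, the id\`ele $\pi^{-1}\varpi$ has valuation $0$ at every $v\nmid\dd$, and its component at $\p$ is the square $\pi^{-1}$. So $\pi^{-1}\varpi\in\nrd(\Delta^+)$ by \eqref{E:norms}. Since $\pi$ is totally positive, we get $\varpi\in F_+^\times\nrd(\Delta^+)$. Thus Frobenius acts trivially.
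\end{proof}

Let $X\subseteq Y_0/A$ and $Z\subseteq Y_0/A^0$ be the components containing the images of $Y_0'$.

\begin{proposition}\label{P:cover}
We have $X\cong\PP^1_{\FF_\ell}$. The extension $\FF_\ell(Z)/\FF_\ell(X)$ is regular and Galois with group $G$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:components}, both $X$ and $Z$ are smooth, projective and geometrically connected over $\FF_\ell$, and $Z$ is the full inverse image of $X$. Over $\overline\FF_\ell$, the curve $X$ is $Y_0'/A'$, which has genus $0$ by Lemma~\ref{L:special}(ii). Every genus $0$ curve over a finite field is isomorphic to $\PP^1$.

The group $A$ permutes transitively the geometric components of $Y_0$ above $X$. By Lemma~\ref{L:special}(i), the stabilizer of each of these components acts faithfully on it. So $Y_0\to Y_0/A$ is an $A$-torsor over a dense open subset of $X$. Over this subset, $Z\to X$ is then a torsor under $A/A^0\cong G$. Regularity holds because $Z$ is geometrically connected.
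\end{proof}

\section{Ramification}\label{S:ramification}

We keep the notation of \S\ref{S:reduction}.

\begin{proposition}\label{P:even}
In rows 1--8, the cover $Z\to X$ has at most three even points.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the set of geometric points of $Y'$ that are fixed by some $g\in A'$ for which $r(g)$ has even order. Define $\Sigma_0\subseteq Y_0'(\overline\FF_\ell)$ in the same way.

Take a point $y\in Y_0'(\overline\FF_\ell)$. The inertia group in $G$ of its image in $Z$ is the image under $r$ of the stabilizer of $y$ in $A'$. The even points of $X$ thus correspond to the $A'$-orbits in $\Sigma_0$. By Lemma~\ref{L:special}(iii), specialization gives an $A'$-equivariant surjection $\Sigma\to\Sigma_0$. So it suffices to show that $A'$ has at most three orbits in $\Sigma$.

Take $[z,1]\in\Sigma$. Its stabilizer in $A'$ is the image of the stabilizer $\Gamma_z$ of $z$ in $\Gamma$. Suppose that $z$ is a cusp. Every element of $\Gamma_z$ is then represented by a unipotent matrix, so its image under $r$ has order a power of $p$. Since $p$ is odd, this contradicts $[z,1]\in\Sigma$.

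Hence $z\in\HH$, and $\Gamma_z$ is a finite group of even order. The set $\Sigma/A'$ therefore injects into the set of elliptic points of even order of $\Gamma\backslash\HH^*$. There are at most three of these by Lemmas~\ref{L:elliptic} and \ref{L:index}.
\end{proof}

\section{Lifting to $\SL_2$}\label{S:lift}

\begin{proposition}\label{P:lift}
Let $p$ be an odd prime, and let $L/\FF_\ell(t)$ be a regular Galois extension with group $G=\PSL_2(\ZZ/p^n\ZZ)$. Suppose that $\ell=2$ or that $L$ has at most three even points. Then $\SL_2(\ZZ/p^n\ZZ)$ is regular over $\FF_\ell$.
\end{proposition}

Put $K=\FF_\ell(t)$, and let $\theta\colon\Gal_K\to G$ be the homomorphism on the absolute Galois group defined by $L$. Pulling back the central extension
\[
1\to\{\pm I\}\to\SL_2(\ZZ/p^n\ZZ)\to G\to1
\]
along $\theta$ gives a class $\alpha\in H^2(K,\ZZ/2\ZZ)$. For a finite separable extension $K'/K$, the restriction of $\theta$ to $\Gal_{K'}$ lifts to $\SL_2(\ZZ/p^n\ZZ)$ if and only if $\alpha$ vanishes over $K'$.

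\begin{lemma}\label{L:Brauer}
There is a separable extension $K'/K$ of degree at most $2$ such that $K'$ is a rational function field over $\FF_\ell$ and $\alpha$ vanishes over $K'$.
\end{lemma}
\begin{proof}
If $\ell=2$, then $H^2(K,\ZZ/2\ZZ)=0$ by Artin--Schreier theory, and we take $K'=K$.

Now let $\ell$ be odd, so that $\alpha\in\Br(K)[2]$. By class field theory, a Brauer class over a global field is determined by its local invariants, and these invariants sum to zero. Let $S$ be the set of places at which $\alpha$ has invariant $1/2$. Then $|S|$ is even.

Let $v$ be a place whose inertia group $I_v$ has image of odd order in $G$. The restriction of $\theta$ to $\Gal_{K_v}$ factors through $Q:=\Gal_{K_v}/(I_v\cap\ker\theta)$. This group is an extension of $\widehat\ZZ$ by a finite group of odd order. Hence
\[
H^2(Q,\ZZ/2\ZZ)=H^2(\widehat\ZZ,\ZZ/2\ZZ)=0,
\]
and so $v\notin S$. It follows that the degrees of the places in $S$ sum to at most $3$.

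If $S$ is empty, take $K'=K$. Otherwise, $S$ consists of a place of degree $1$ and a place of degree at most $2$. After changing the coordinate $t$, we may assume that the first is $\infty$. The second is then given by a monic irreducible polynomial $f(t)$ of degree $1$ or $2$. Choose a non-square $c\in\FF_\ell^\times$ and set
\[
K':=K\big(\sqrt{cf(t)}\,\big).
\]
This field has genus $0$ and constant field $\FF_\ell$, so it is rational over $\FF_\ell$. The place $f$ ramifies in $K'$. The place $\infty$ ramifies if $\deg f=1$ and is inert if $\deg f=2$. Both places of $S$ thus have local degree $2$, and all local invariants of $\alpha$ over $K'$ vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lift}]
Take $K'$ as in Lemma~\ref{L:Brauer}, and let $\widetilde\theta\colon\Gal_{K'}\to\SL_2(\ZZ/p^n\ZZ)$ be a lift of $\theta$. Let $H$ be the image under $\widetilde\theta$ of the absolute Galois group of $K'\overline\FF_\ell$. We must show that $H=\SL_2(\ZZ/p^n\ZZ)$.

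The group $G$ is generated by the images of the elementary matrices, which have odd order. So $G$ has no subgroup of index $2$. Since $L/K$ is regular and $[K':K]\leq2$, the group $H$ maps onto $G$. In particular, $H$ contains one of the matrices $\pm\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. It therefore contains their square $-I$, and the proposition follows.
\end{proof}

\section{Proof of Theorems~\ref{T:main} and \ref{T:covers}}

\subsection{Proof of Theorem~\ref{T:covers}}
Combine Propositions~\ref{P:cover} and \ref{P:even}.\qed

\subsection{The case $p=\ell$}
This case is a well-known application of Lang's theorem \cite{Lang}. We include the argument for completeness.

\begin{lemma}\label{L:Lang}
For every $n\geq1$, the group $H=\SL_2(\ZZ/\ell^n\ZZ)$ is regular over $\FF_\ell$.
\end{lemma}
\begin{proof}
Let $W_n$ be the ring scheme of Witt vectors of length $n$ over $\FF_\ell$. Then $\mathbf G:=\SL_2(W_n)$ is a smooth connected algebraic group over $\FF_\ell$ with $\mathbf G(\FF_\ell)=H$. The open subset on which the upper left entry is invertible is isomorphic to $W_n^\times\times W_n\times W_n$. So $\mathbf G$ is a rational variety.

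The Lang map $\mathbf G\to\mathbf G$ is a Galois cover with group $H$. It gives a Galois extension $E/\FF_\ell(x_1,\dots,x_{3n})$ with group $H$ and constant field $\FF_\ell$. Put $d=|H|$ and $K=\FF_\ell(t)$. The compositum of $E$ and $\FF_{\ell^d}(t)$ is Galois over $K(x_1,\dots,x_{3n})$ with group $H\times\ZZ/d\ZZ$.

Since $K$ is Hilbertian \cite[Chapter 13]{FJ}, we can specialize the $x_i$ to elements of $K$ without changing this group. We obtain an $H$-extension $L/K$ that is linearly disjoint from $\FF_{\ell^d}(t)$. The constant field of $L$ has degree dividing $d$ over $\FF_\ell$, so it must be $\FF_\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

\begin{lemma}\label{L:Goursat}
Write $N=\prod_p p^{n_p}$. A subgroup of $\SL_2(\ZZ/N\ZZ)$ that maps onto each factor $\SL_2(\ZZ/p^{n_p}\ZZ)$ is the whole group.
\end{lemma}
\begin{proof}
The group $\SL_2(\ZZ/p^n\ZZ)$ is generated by elements of $p$-power order, so each of its simple quotients has order divisible by $p$. Considering composition factors, we find that such a quotient is either $\ZZ/p\ZZ$ or $\PSL_2(\FF_p)$ with $p\geq5$. Thus the factors belonging to different primes have no simple quotient in common. The claim follows from Goursat's lemma by induction on the number of factors.
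\end{proof}

Let $\ell$ be the characteristic of $k$. Regularity is preserved under extension of the ground field, so we may assume that $k=\FF_\ell$.

Let $p^n$ be a prime power exactly dividing $N$; note that $p$ is odd. We claim that $\SL_2(\ZZ/p^n\ZZ)$ is regular over $\FF_\ell$. For $p=\ell$, this is Lemma~\ref{L:Lang}. For $p\neq\ell$, Theorems~\ref{T:adapted} and \ref{T:covers} give a regular $\PSL_2(\ZZ/p^n\ZZ)$-extension of $\FF_\ell(t)$, which has at most three even points if $\ell$ is odd. The claim then follows from Proposition~\ref{P:lift}.

Taking the product over the primes dividing $N$, we obtain a homomorphism
\[
\Gal_{\FF_\ell(t)}\to\SL_2(\ZZ/N\ZZ).
\]
The image of $\Gal_{\overline\FF_\ell(t)}$ maps onto every factor, so it is the whole group by Lemma~\ref{L:Goursat}. Therefore, $\SL_2(\ZZ/N\ZZ)$ and all of its quotients are regular over $\FF_\ell$.\qed

\subsection{Proof of Corollary~\ref{C:global}}
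Let $K$ be a global function field, and write $N=2^aM$ with $M$ odd. Since $K$ is Hilbertian, Theorem~\ref{T:main} gives a surjection $\Gal_K\to\SL_2(\ZZ/M\ZZ)$. By Shafarevich's theorem \cite[Theorem 9.6.1]{NSW}, every finite solvable group is a Galois group over every global field. This applies to $\SL_2(\ZZ/2^a\ZZ)$. Part (i) now follows from Lemma~\ref{L:Goursat}, and it implies (ii) for function fields.

Finally, let $K$ be a number field with Galois closure $\widetilde K$ over $\QQ$. For each $p\geq5$, \cite[Theorem 1.1]{Zyw} provides a Galois extension $L_p/\QQ$ with group $\PSL_2(\FF_p)$. Since this group is simple, we have $L_p\cap\widetilde K=\QQ$ whenever $|\PSL_2(\FF_p)|>[\widetilde K:\QQ]$. For such $p$, the extension $L_pK/K$ has group $\PSL_2(\FF_p)$.\qed

\end{document}
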